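\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{para}[theorem]{}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bcH}{\overline{\cH}}
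\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\rec}{rec}

\begin{document}

\title{Ordinary splitting of reductions of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an abelian surface with real multiplication over a number field has infinitely many reductions which are ordinary and which are isomorphic, over the residue field itself, to a product of two elliptic curves. The only exceptions are the absolutely simple CM surfaces, which have no such reduction. This strengthens a theorem of Shankar and Tang. In place of Arakelov theory, the proof uses Artin reciprocity and the dynamics of Hecke orbits in Serre--Tate coordinates.
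\end{abstract}

\maketitle

\section{Introduction}

\subsection{Infinitely many ordinary split reductions}
Let $A$ be an abelian surface with real multiplication over a number field $K$. Shankar and Tang \cite[Theorem 1]{ST} proved that the reduction $A_v$ is geometrically nonsimple for infinitely many primes $v$. Such a reduction is either ordinary or supersingular. Every supersingular surface is geometrically nonsimple, so their theorem leaves open the possibility that all the ordinary reductions of $A$ are absolutely simple. This does happen when $A$ is absolutely simple and has complex multiplication. We show that it happens in no other case, and that the splitting can be found without extending the residue field $\bF_v$.

\begin{theorem}\label{main}
Let $A$ be an abelian surface over a number field $K$ such that $\End(A)\otimes\bQ$ contains a real quadratic field $F$. The following are equivalent.
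\begin{enumerate}
\item $A_{\overline K}$ is not a simple abelian surface with complex multiplication.
\item There are infinitely many primes $v$ of $K$ at which $A$ has good ordinary reduction and $A_v$ is isomorphic over $\bF_v$ to a product of two isogenous elliptic curves over $\bF_v$.
\end{enumerate}
\end{theorem}

Condition (1) always holds when $K=\bQ$, and we obtain the following consequence.

\begin{corollary}\label{newform}
Let $\sum a_nq^n$ be a newform of weight $2$ whose coefficients generate a real quadratic field. Then $a_p$ is a nonzero rational integer for infinitely many primes $p$.
\end{corollary}

\subsection{A heuristic}
Suppose that $K=\bQ$ and $\End(A_{\overline\bQ})\otimes\bQ=F$. The trace of Frobenius at $p$ is an integer $a_p$ of $F$, both of whose conjugates have absolute value at most $2\sqrt p$. Up to constants there are $p$ such integers, of which $\sqrt p$ are rational. For large $p$, the reduction splits over $\bF_p$ when $a_p\in\bZ$, and it is supersingular when $a_p=0$. One therefore expects about $\sqrt x/\log x$ split primes up to $x$, nearly all of them ordinary; see Van Hirtum \cite{VH} for a precise model. The split primes have density zero (see \cite{KSW,Wa}), so the fact that the ordinary primes have density one gives no information about them.

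\subsection{Related results}
Charles \cite{Ch} proved that two elliptic curves over a number field become geometrically isogenous modulo infinitely many primes, and \cite{ST} carried his method over to Hilbert modular surfaces. The hypothesis of real multiplication was removed by Shankar, Shankar, Tang and Tayou \cite{SSTT} for surfaces with potentially good reduction everywhere, and by Tayou \cite{Ta} in general. David, Fu and Wang \cite{DFW} have recently made the theorem of Charles quantitative. These results concern geometric fibers. They are proved by estimating intersection numbers to which ordinary and supersingular primes both contribute, and they do not decide which kind of prime is produced.

Theorem~\ref{main} settles this question under the hypotheses of \cite{ST}. It is a qualitative statement: we prove no lower bound for the number of such primes up to $x$. We also do not treat surfaces with $\End(A)=\bZ$.

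\subsection{The strategy of the proof}
We describe the case $K=\bQ$ and $\End(A_{\overline\bQ})=\cO_F$. Choose a rational function $f$ on the Hilbert modular surface whose zeros and poles are compact Hirzebruch--Zagier divisors. Choose also a prime $\ell=\fl\fl'$, split in $F$, at which $A$ is ordinary and absolutely simple. Let $C\subset A[\fl^{2n}]$ be cyclic of order $\ell^{2n}$. The algebraic number $f(A/C)$ is a unit away from the primes of geometrically nonsimple reduction. Let $a_C$ be the Galois character on $C$, and let $\varepsilon$ be the cyclotomic character. There are two steps.

\begin{itemize}
\item In the global step, we apply Artin reciprocity to the number $f(A/C)$ and the character $(a_C^2/\varepsilon)^{120}$. This character is trivial on Frobenius at every supersingular prime. So if no ordinary prime divides any $f(A/C)$, then the local symbols above $\ell$ have product $1$.

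\item In the local step, we let $n\to\infty$. The Hecke translates that matter accumulate on a formal curve in a Serre--Tate deformation space, and increasing $n$ moves them by an automorphism of infinite order. The relations from the global step, for $\fl$ and $\fl'$ together, become an identity of power series. This identity forces $f$ to be constant on the formal curve modulo $\ell$. That is impossible, because the curve is Zariski dense.
\end{itemize}

To obtain the splitting over $\bF_v$, we use divisors attached to an element of order at least $4$ in the discriminant group. Over a general number field, we must also separate the contributions of the Galois conjugates of $A$.

The use of a reciprocity law to produce primes of a given reduction type goes back to Elkies \cite{El}. The action of the endomorphisms of a closed point on its deformation space was exploited by Chai \cite{Chai} for Zariski density, and by Hida \cite{Hi} for nonvanishing. The products in \S\ref{sub_limit} are modelled on the norm operator of Coleman \cite{Co}. Maulik and Tayou \cite{MT} used divisors attached to nonzero cosets to study reductions of Brauer classes.

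\subsection{Organization of the paper}
In \S\ref{sec_HZ}, we construct $f$ and prove a symmetry of its Hecke translates. We carry out the local analysis in \S\ref{sec_local}, and we apply the reciprocity law in \S\ref{sec_global}. The two are combined in \S\ref{sec_proof}.

\subsection{Notation and conventions}
We write $\cO$, $\fd$ and $D$ for the ring of integers, the different and the discriminant of $F$, and $a\mapsto a'$ for its nontrivial automorphism. We put $\End^0=\End\otimes\bQ$; endomorphisms are taken over the base field. A homomorphism $\psi$ between abelian surfaces with $\cO$-action is \emph{linear} if $\psi a=a\psi$ for all $a\in\cO$, and \emph{conjugate-linear} if $\psi a=a'\psi$. The letter $\varphi$ denotes Euler's function, and $\log$ is the $\ell$-adic logarithm.

For a finite extension $E/\bQ_\ell$, the reciprocity map $\rec_E$ sends units to inertia. We normalize it so that the $\ell$-adic cyclotomic character satisfies
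\begin{equation}\label{lcft}
\varepsilon(\rec_E\beta)=\Nm_{E/\bQ_\ell}(\beta)^{-1}\qquad(\beta\in\cO_E^\times).
\end{equation}
We often use that a root of unity of degree at most $4$ over $\bQ$ has order dividing $120$.

\numberwithin{theorem}{subsection}

\section{Special divisors and a symmetry of Hecke orbits}\label{sec_HZ}
In this section, we describe Hirzebruch--Zagier divisors in terms of N\'eron--Severi groups and give a criterion for splitting over a finite field. We then construct the function $f$.

\subsection{The Hilbert modular surface and special classes}

\begin{para}\label{moduli}
Fix a fractional ideal $\fc$ of $F$. An \emph{RM surface} is an abelian surface $B$ with an action of $\cO$ and a $\fc$-polarization. The latter is an $\cO$-linear map from $\fc$ to the symmetric linear homomorphisms $B\to B^\vee$, which takes totally positive elements to polarizations and induces an isomorphism $B\otimes_\cO\fc\cong B^\vee$.

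Let $\cH$ be the moduli stack of RM surfaces. By \cite{Ra} and \cite[\S2]{DP}, it has a toroidal compactification $\bcH$ which is normal, proper and flat over $\bZ$, with geometrically integral fibers of dimension $2$. An RM surface over a discretely valued field specializes to a point of $\cH$ if and only if it has potentially good reduction.

The coarse space of $\cH_\bC$ is a quotient $\Gamma\backslash\bH^2$, and the quotient map is unramified outside a discrete set. Adding the cusps, which are indexed by the ideal classes of $F$, gives a normal projective surface. A resolution of this surface has irregularity zero, so its divisor class group is finitely generated. See \cite[Chapters I, II, IV]{vdG}.
\end{para}

Let $B$ be an RM surface over an algebraically closed field, and let $P\subset\NS(B)$ be the image of $\fc$. The intersection form on $P$ is $(x,y)=\Tr(xy')/\Nm\fc$. It has fundamental discriminant $D$, so $P$ is primitive in the even lattice $\NS(B)$. We have
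\[P^\vee/P=\fc\fd^{-1}/\fc\cong\cO/\fd.\]
The exponent of this group is $D$ for odd $D$, and $D/2$ for even $D$. In particular, it always contains an element of order at least $4$.

\begin{defn}
Write $\xi\in\NS(B)$ as $\xi_P+s$, with $\xi_P\in P^\vee$ and $s$ orthogonal to $P$. If $s\neq0$, we call $s$ a \emph{special class} of \emph{type} $(m,\mu)$, where $m=-(s,s)/2$ and $\mu=\xi_P\bmod P$. We call $m$ the \emph{norm} of $s$; it is positive by the Hodge index theorem.
\end{defn}

\begin{lemma}\label{quat}
A special class $s$ of norm $m$ determines a conjugate-linear element of $\End^0(B)$ which, together with $F$, generates the quaternion algebra $\Delta_m=(D,m\Nm\fc)_\bQ$. This algebra is ramified at every odd prime $q$ which is inert in $F$ and has $\ord_q(m)$ odd.

If the base field is $\overline\bF_p$, then $B$ is either supersingular or isogenous to the square of an ordinary elliptic curve. In the second case, no such $q$ splits in the CM field of that curve.
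\end{lemma}
\begin{proof}
Fix a totally positive $c\in\fc$. For $x\in\NS(B)_\bQ$, let $\phi_x\colon B\to B^\vee$ be the associated rational homomorphism, and put $\sigma_x=\phi_c^{-1}\phi_x$. This self-adjoint element is a root of its Pfaffian polynomial $(Tc-x,Tc-x)/(c,c)$. Thus $\sigma_x^2=-(x,x)/(c,c)$ for $x\perp c$, and orthogonal vectors in $c^\perp$ give anticommuting elements. Hence $\sigma_s$ anticommutes with $\sigma_{c\sqrt D}=\sqrt D$, and $\sigma_s^2=m\Nm\fc/\Nm c$. This gives $\Delta_m$. It is ramified at $q$ because $\ord_q(\Nm\fc)$ is even.

If a surface over $\overline\bF_p$ is not isogenous to a square, then its endomorphism algebra has a field as a direct factor, so it cannot contain $\Delta_m$. If $B$ is isogenous to the square of an ordinary curve with CM field $k$, then $\Delta_m\subset M_2(k)$, so $k$ splits $\Delta_m$.
\end{proof}

\begin{lemma}\label{product}
Let $B$ be an ordinary abelian surface over a finite field $\bF$.
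\begin{enumerate}
\item If $\End^0(B)$ is not commutative, then $B$ is isomorphic over $\bF$ to a product of two isogenous elliptic curves.
\item Suppose that $B$ is an RM surface, and that $B_{\overline\bF}$ has a special class of type $(m,\mu)$ with $\mu$ of order at least $4$. Then $\End^0(B)$ is not commutative.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A simple ordinary abelian variety has commutative endomorphism algebra, so $B$ is isogenous to the square of an elliptic curve. Its Frobenius $\pi$ generates an imaginary quadratic order. Under the equivalence of categories of Deligne \cite{De}, $B$ corresponds to a torsion-free $\bZ[\pi]$-module of rank $2$. A finitely generated torsion-free module over a quadratic order is a direct sum of modules of rank one \cite{BF}. The two summands correspond to the required elliptic curves.

(2) By Lemma~\ref{quat}, the lattice $\NS(B_{\overline\bF})/P$ has rank $2$. Frobenius acts on it with finite order. It preserves the map to $P^\vee/P$, because it fixes $P$ and the intersection form.

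Suppose that $1$ is not an eigenvalue. Then the minimal polynomial is one of $T+1$, $T^2+1$, $T^2\pm T+1$. Its value at $1$ lies in $\{1,2,3\}$ and kills $\mu$, which is a contradiction. So some special class $s$ is fixed by Frobenius. The element $\sigma_s$ is then defined over $\bF$, and it does not commute with $F$.
\end{proof}

\begin{para}\label{HZ}
Let $B_z$ be the RM surface attached to $z\in\bH^2$, and let $L$ be the orthogonal complement of $P$ in $H^2(B_z,\bZ)$. Since $H^2$ is unimodular, its projection to $L_\bQ$ is $L^\vee$, and this identifies $L^\vee/L$ with $P^\vee/P$. We define the type of $s\in L^\vee$ as above. If $s$ has positive norm, then the locus $\bH_s\subset\bH^2$ on which it is a Hodge class is a smooth connected curve, and this curve determines the line $\bQ s$.

The sum of the $\bH_s$ over all $s$ of type $(m,\mu)$ descends to an algebraic curve $Z(m,\mu)$, a Hirzebruch--Zagier divisor; see \cite[Chapters V, IX]{vdG}. We assume $2\mu\ne0$, so that this sum is reduced. The curve $Z(m,\mu)$ is the locus of RM surfaces with a special class of type $(m,\mu)$, and is therefore defined over $\bQ$. Let $\cZ(m,\mu)$ be its closure in $\bcH$.

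Write $H^1(B_z,\bZ)$ as a sum of two invertible $\cO$-modules. Their second exterior powers span a hyperbolic plane in $L$. It follows that $Z(m,\mu)$ is nonempty for every positive $m\in\Nm(\mu)/\Nm\fc+\bZ$.
\end{para}

\begin{lemma}\label{function}
Let $J$ be an infinite set of positive elements of $\Nm(\mu)/\Nm\fc+\bZ$ which lie in distinct square classes. Suppose that $\Delta_m$ is a division algebra for all $m\in J$.
\begin{enumerate}
\item For $m\in J$, every geometric point of $\cZ(m,\mu)$ lies in $\cH$ and has a special class of type $(m,\mu)$.
\item There is a nonconstant rational function $f$ on $\bcH$ with
\[\Div(f)=\sum_{m\in I}c_m\cZ(m,\mu),\]
where $I\subset J$ is finite, the $c_m$ are nonzero integers, and some $c_m$ is positive.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Such a point is a specialization, along a discrete valuation, of a point of $Z(m,\mu)$. A quaternion division algebra cannot act on the rational character group of a torus of dimension $1$ or $2$, so the surface in question has potentially good reduction. Specialization of N\'eron--Severi groups preserves intersection numbers, and hence types.

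(2) The curves $Z(m,\mu)$ have no common components, and they avoid the cusps. By \ref{moduli}, a nontrivial combination of them is the divisor of a function $f$ which is invertible at the cusps. By Hilbert's Theorem 90 we may take $f$ to be defined over $\bQ$. The fibers of $\bcH$ are integral, so we can remove all vertical components from $\Div(f)$ by multiplying $f$ by a rational number.
\end{proof}

Since $\bcH$ is normal, $f$ is invertible away from $\Div(f)$. So if $B$ is an RM surface over a finite extension of $\bQ_p$, then $f(B)$ is a unit, unless $B$ has potentially good reduction and its geometric special fiber has a special class of type $(m,\mu)$ with $m\in I$.

\subsection{Hecke orbits}

\begin{para}\label{hecke}
Let $\ell>5$ be a prime which splits as $\fl\fl'$ in $F$, where $\fl$ has a totally positive generator $\lambda$. Let $B$ be an RM surface and let $C\subset B[\fl^k]$ be a maximal isotropic subgroup. We give $B/C$ the $\fc$-polarization for which $c\in\fc$ pulls back to $\lambda^kc$. A special class of type $(m,\mu)$ on $B/C$ then pulls back to one of type $(\ell^km,\lambda^k\mu)$ on $B$.

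In characteristic zero, let $\cC_n(B,\fl)$ be the set of cyclic subgroups of order $\ell^{2n}$ of the geometric points of $B[\fl^{2n}]$. Put
\[(T_{\fl,n}f)(B)=\prod_{C\in\cC_n(B,\fl)}f(B/C).\]
We make the same definitions for $\fl'$, using the generator $\lambda'$.
\end{para}

The next proposition is a version with multiplicities of the symmetry in \cite[Lemma 4.3.1]{ST}. Related symmetries of Borcherds products are studied in \cite{HM}.

\begin{proposition}\label{symmetry}
For $f$ as in Lemma~\ref{function}, we have $T_{\fl,n}f=T_{\fl',n}f$.
\end{proposition}
\begin{proof}
We compare divisors on $\bH^2$. Write $H^1(B_z,\bZ_\ell)=H_\fl\oplus H_{\fl'}$, so that $L\otimes\bZ_\ell=H_\fl\otimes H_{\fl'}$. The subgroups $C\in\cC_n(B_z,\fl)$ correspond to the sublattices $H_C\subset H_\fl$ with cyclic quotient of order $\ell^{2n}$. Pullback identifies the lattice $L^\vee$ of $B_z/C$ with the set of $s\in L^\vee$ which lie in $H_C\otimes H_{\fl'}$ at $\ell$. Therefore
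\[\Div(T_{\fl,n}f)=\sum_{m\in I}c_m\sum_{s\text{ of type }(\ell^{2n}m,\,\lambda^{2n}\mu)}\#\{C: s\in H_C\otimes H_{\fl'}\}\cdot\bH_s .\]
The tensor $s$ is diagonal in suitable bases of $H_\fl$ and $H_{\fl'}$, so the multiplicity is unchanged when we exchange $\fl$ and $\fl'$. The type is also unchanged, because $\lambda\equiv\lambda'\pmod\fd$.

The ratio of the two functions thus has neither zeros nor poles, and is constant by the Koecher principle. Since $\fl$ and $\fl'$ are principal, our isogenies preserve the ideal class of a cusp $\kappa$. Both functions therefore take the nonzero value $f(\kappa)^{\#\cC_n}$ at $\kappa$, and the constant is $1$.
\end{proof}

\section{Hecke orbits at an ordinary place}\label{sec_local}
Throughout this section, $\ell$ is as in \ref{hecke} and $B_0$ is an ordinary, absolutely simple RM surface over $\bF_\ell$. By Lemma~\ref{quat}, the function $f$ is invertible at every point of $\cH(\overline\bF_\ell)$ isogenous to $B_0$.

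Let $B$ be a lift of $B_0$ to $\bZ_\ell$. For $C\in\cC_n(B,\fl)$, let $\ell^{i(C)}$ be the order of the intersection of $C$ with the connected part $B[\fl^\infty]^0$. Our goal is to describe the behavior, as $n\to\infty$, of
\[U_n(B,\fl)=\prod_{C\in\cC_n(B,\fl),\ i(C)\geq n}f(B/C)\in\bZ_\ell^\times.\]
Let $a_C$ be the character by which the Galois group of $\bQ_\ell(C)$ acts on $C$. Inertia acts by $\varepsilon$ on the connected part of $B[\fl^\infty]$, and trivially on the \'etale quotient. Hence, on the inertia group of $\bQ_\ell(C)$,
\begin{equation}\label{inertia}
a_C\equiv\varepsilon\pmod{\ell^{i(C)}},\qquad a_C\equiv1\pmod{\ell^{2n-i(C)}}.
\end{equation}

\subsection{Serre--Tate coordinates}

\begin{para}\label{ST}
The algebra $M=\End^0(B_0)$ is a quartic CM field. Each of $B_0[\fl^\infty]$ and $B_0[\fl'^\infty]$ is the product of an \'etale group and a connected group of height one. By Tate's theorem, $\End(B_0)\otimes\bZ_\ell=\bZ_\ell^4$. Let $e_1,e_2\colon M\to\bQ_\ell$ give the action on the \'etale parts at $\fl$ and $\fl'$ respectively. Then $\alpha\in M$ acts on the connected parts by $e_1(\overline\alpha)$ and $e_2(\overline\alpha)$. Let $\fL_1,\fL_2$ be the primes of $M$ defined by these last two embeddings. The Frobenius endomorphism generates the ideal $\fL_1\fL_2$.

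We recall Serre--Tate theory in this setting \cite[Theorems 1.2.1 and 2.1]{Ka}. The deformation space of the RM surface $B_0$ is
\[\cG_1\times\cG_2=\Spf\bZ_\ell[[X,Y]],\]
where $\cG_1$ and $\cG_2$ are the deformation spaces of $B_0[\fl^\infty]$ and $B_0[\fl'^\infty]$. Each is canonically a formal group over $\bZ_\ell$, isomorphic to $\widehat{\mathbb G}_m$ over $W(\overline\bF_\ell)$. We write $[b]$ for multiplication by $b\in\bZ_\ell$, and $B_{(x,y)}$ for the deformation with coordinates $(x,y)$. An element $\alpha\in\End(B_0)$ lifts to a homomorphism $B_{(x,y)}\to B_{(\tilde x,\tilde y)}$ if and only if
\begin{equation}\label{lift}
[e_1(\overline\alpha)]x=[e_1(\alpha)]\tilde x\quad\text{and}\quad[e_2(\overline\alpha)]y=[e_2(\alpha)]\tilde y.
\end{equation}

For an ordinary RM surface $B$ over an $\ell$-adically complete base, put $\Phi B=B/B[\fl^2]^0$. Finally, let $\cB$ be the RM surface over $\bF_\ell[[Y]]$ obtained from the universal deformation by setting $\ell=X=0$.
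\end{para}

\begin{lemma}\label{alpha}
For every sufficiently divisible $h\geq1$, there is $\alpha\in\End(B_0)$ such that $(\alpha)=\fL_1^{2h}$, $\alpha\overline\alpha=\lambda^{2h}$, and $u=e_2(\overline\alpha/\alpha)$ lies in $1+\ell\bZ_\ell$. The number $u$ depends only on $h$ and on the linear isogeny class of $B_0$, and it is not a root of unity. With $u_0=e_1(\overline\alpha/\alpha)\in\ell\bZ_\ell$, we have
\[\Phi^hB_{(x,y)}\cong B_{([u_0]x,\,[u]y)}.\]
\end{lemma}
\begin{proof}
The order $\End(B_0)$ is maximal at $\ell$, so some power $\fL_1^{h_0}$ has a generator $\alpha_0$ in it. Then $\alpha_0\overline\alpha_0=\epsilon\lambda^{h_0}$ with $\epsilon\in\cO^\times$. We take for $\alpha$ a power of $(\alpha_0^2/\epsilon)^{\ell-1}$.

The first two conditions determine $\alpha\in M$ up to a root of unity, so the third determines $u$. The element $\overline\alpha/\alpha$ is not a unit of $M$, so $u$ is not a root of unity. By \eqref{lift}, $\alpha$ lifts to an isogeny $B_{(x,y)}\to B_{([u_0]x,[u]y)}$. Its kernel is the connected part of the $\fl^{2h}$-torsion, and it multiplies polarizations by $\lambda^{2h}$.
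\end{proof}

\subsection{The limit of the products $U_n$}\label{sub_limit}

\begin{proposition}\label{limit}
There are power series $G_n\in\bZ_\ell[[Y]]^\times$, for $n\geq0$, with the following properties.
\begin{enumerate}
\item $G_{n+h}=G_n\circ[u]$.
\item For $x,y\in\ell\bZ_\ell$, the ratio $U_n(B_{(x,y)},\fl)/G_n(y)$ tends to $1$ as $n\to\infty$.
\item In $\bF_\ell[[Y]]^\times$, we have
\[\prod_{n=1}^h\frac{G_n}{G_{n-1}^\ell}=\frac{f(\cB)\circ[u]}{f(\cB)}.\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $B$ be a lift to $\bZ_\ell$ of one of the surfaces $\Phi^jB_0$. For $r\geq0$, put
\[(N_rf)(B)=\prod_{C\in\cC_r(B,\fl),\ i(C)=r}f(B/C).\]
In particular, $N_0f=f$. We first establish three properties of these products.

For $0\le r\le n$, exactly $\varphi(\ell^r)$ subgroups $C\in\cC_n(B,\fl)$ have $i(C)=2n-r$. Dividing them by $B[\fl^{2n-2r}]^0$ gives the $\varphi(\ell^r)$ subgroups which occur in $(N_rf)(\Phi^{n-r}B)$. So
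\begin{equation}\label{factor}
U_n(B,\fl)=\prod_{r=0}^n(N_rf)(\Phi^{n-r}B).
\end{equation}

Next, if $C$ occurs in $N_rf$, then \eqref{inertia} shows that $\varepsilon\equiv1\pmod{\ell^r}$ on the inertia group of $\bQ_\ell(C)$. We group the factors into Galois orbits and apply \eqref{lcft} to get
\begin{equation}\label{small}
(N_rf)(B)\equiv1\pmod{\ell^r}.
\end{equation}

Lastly, write $B=B_{(x,y)}$ in the coordinates attached to its special fiber. Let $\zeta\in\cG_1$ have exact order $\ell^r$, with $r\geq1$. By \eqref{lift}, $\lambda^r$ lifts to an isogeny $B_{(x,y)}\to B_{(x+\zeta,y)}$, and $\lambda^{r-1}$ does not. Here the sum is taken in $\cG_1$. The kernel $C$ of this isogeny therefore does not contain $B[\fl]$, so it is cyclic of order $\ell^{2r}$, and $i(C)=r$. The kernel determines the target as a deformation, and hence determines $\zeta$. By counting, we obtain all the subgroups which occur in $N_rf$. Thus $N_rf$ is given by the power series
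\begin{equation}\label{series}
\prod_\zeta f(X+\zeta,Y)\in\bZ_\ell[[X,Y]]^\times,\qquad\text{which is congruent to }f^{\varphi(\ell^r)}\text{ modulo }\ell.
\end{equation}

We now construct $G_n$. For $j\geq0$, let $F_{j,r}\in\bZ_\ell[[X,Y]]^\times$ be the function $(N_rf)\circ\Phi^j$ on the deformation space of $B_0$. By Lemma~\ref{alpha},
\[F_{j+h,r}(X,Y)=F_{j,r}([u_0]X,[u]Y).\]
Put $f_{j,r}(Y)=F_{j,r}(0,Y)$, and extend this to all $j\in\bZ$ by the rule $f_{j+h,r}=f_{j,r}\circ[u]$.

By \eqref{small}, all values of $f_{j,r}$ on $\ell\bZ_\ell$ are $1$ modulo $\ell^r$. Any limit point of the sequence $(f_{n-r,r})_r$ in the compact ring $\bZ_\ell[[Y]]$ is therefore identically $1$ on $\ell\bZ_\ell$, and so equals $1$. Hence this sequence tends to $1$, and the product
\[G_n=\prod_{r\geq0}f_{n-r,r}\]
converges in the $(\ell,Y)$-adic topology. It satisfies (1).

For (2), we compare $G_n(y)$ with \eqref{factor}. In both products, the factors with $r\geq n/2$ are $1$ modulo $\ell^{\lceil n/2\rceil}$. Let $t=\lfloor n/(2h)\rfloor$. For $r<n/2$, we have
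\[F_{n-r,r}(x,y)=F_{n-r-ht,r}([u_0^t]x,[u^t]y)\equiv f_{n-r,r}(y)\pmod{\ell^t},\]
because $[u_0^t]x\in\ell^t\bZ_\ell$. This proves (2).

For (3), we use \eqref{series} to write $G_n\equiv\prod_rf_{n-r,0}^{\varphi(\ell^r)}\pmod\ell$. The integer $\varphi(\ell^r)-\ell\varphi(\ell^{r-1})$ is $-1$ for $r=1$, and $0$ for $r\geq2$. Hence
\[G_n/G_{n-1}^\ell\equiv f_{n,0}/f_{n-1,0}\pmod\ell.\]
The product over $1\le n\le h$ telescopes, and $f_{0,0}$ reduces to $f(\cB)$.
\end{proof}

\subsection{Two lemmas in characteristic $\ell$}

\begin{lemma}\label{dense}
\begin{enumerate}
\item An element of $\bF_\ell((Y))$ fixed by a positive power of $[u]$ is constant.
\item The generic fiber of $\cB$ maps to the generic point of $\cH_{\bF_\ell}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The automorphism $[u]$ of $\bF_\ell((Y))$ has infinite order, since $u$ is not a root of unity. If a power of it fixes a nonconstant element, then it fixes a nonzero element $g$ of positive valuation. But $\bF_\ell((Y))$ is a finite extension of $\bF_\ell((g))$, and so has only finitely many automorphisms over it.

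(2) Let $E\subset\bF_\ell((Y))$ be the residue field of the image point on the coarse space. The deformation space is finite over the completion of the coarse space, so $E$ is not algebraic over $\bF_\ell$. Suppose that $E$ has transcendence degree $1$.

The operation $\Phi$ is an endomorphism of the ordinary locus. It is injective on geometric points, since we recover $B$ by dividing $\Phi B$ by the \'etale part of its $\fl^2$-torsion. By Lemma~\ref{alpha}, $\Phi^h\cB\cong[u]^*\cB$. Hence $[u]^*E\subset E$, and this extension is purely inseparable. So $[u]^*E=E^{\ell^e}$ for some $e\geq0$. As $[u]^*$ preserves the $Y$-adic valuation, we must have $e=0$. Thus $[u]^*$ is an automorphism of $E$. The automorphism group of a global function field is finite, and this contradicts (1).
\end{proof}

\begin{lemma}\label{rankone}
Let $B$ be an RM surface over an algebraically closed field of characteristic $\ell$ which cannot be defined over $\overline\bF_\ell$. Then any two special classes on $B$ are proportional.
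\end{lemma}
\begin{proof}
Otherwise $B$ has Picard number at least $4$. By the classification of endomorphism algebras, it is then isogenous to $E^2$ for an elliptic curve with $\End(E)\neq\bZ$. Such a curve is defined over $\overline\bF_\ell$. So $B$ is the quotient of a surface $B_1$, defined over $\overline\bF_\ell$ and carrying an action of $\cO$, by an $\cO$-stable finite subgroup scheme.

The groups $B_1[\fl^\infty]$ and $B_1[\fl'^\infty]$ have dimension one, so their connected finite subgroups are kernels of powers of Frobenius. Hence our subgroup scheme is defined over $\overline\bF_\ell$. The same then holds for $B$, together with its $\cO$-action and its polarization.
\end{proof}

\section{The reciprocity law}\label{sec_global}
In this section, we choose $f$ and $\ell$, and we show that the absence of suitable ordinary primes would impose a relation on the products $U_n$.

We assume that $\End(A)=\End(A_{\overline K})=\cO$. The symmetric homomorphisms $A\to A^\vee$ form an invertible $\cO$-module with a notion of positivity. We identify it with a fractional ideal $\fc$, so that $A$ is an RM surface over $K$.

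Fix a finite Galois extension $K_1/\bQ$ containing $K$ and the narrow Hilbert class field of $F$. For $\sigma\in\Gal(K_1/\bQ)$, we have the conjugate RM surface $A^\sigma$. We take $K_1$ so large that $A$ is semistable over it, all homomorphisms between the $A^\sigma$ are defined over it, and $A$ is ordinary at a set of primes of $K_1$ of density one. The last condition can be met by the theorem of Katz in \cite[pp.~370--372]{Og}.

\subsection{The choice of the auxiliary data}
Let $B/K_1$ be an abelian surface with an action of $\cO$, with good reduction at $v$, and let $\pi$ be the Frobenius of $B_v$. We put
\[t_v(B)=\pi^{120}+\overline\pi^{120}\in F.\]
For a prime $\fp$ of $F$ of a different residue characteristic, $\pi$ acts semisimply on the plane $V_\fp B$, with trace in $F$ and determinant $\#\bF_v$. If $B_v$ is supersingular, then the ratio of the two eigenvalues is a root of unity of degree at most $4$. Therefore
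\begin{equation}\label{scalar}
\pi^{120}\text{ is a scalar on }V_\fp B\text{ whenever }B_v\text{ is supersingular.}
\end{equation}

\begin{lemma}\label{monodromy}
Let $B_1,B_2$ be abelian surfaces over $K_1$ with actions of $\cO$ and with geometric endomorphism ring $\cO$. Suppose that there is no linear isogeny between them over $\overline\bQ$. For a prime $\fp$ of $F$ which is split over $\bQ$, the image of Galois in $\PGL(V_\fp B_1)\times\PGL(V_\fp B_2)$ is Zariski dense. Moreover, $t_v(B_1)\neq t_v(B_2)$ for a set of primes $v$ of density one.
\end{lemma}
\begin{proof}
By Faltings \cite{Fa}, each $V_\fp B_i$ is absolutely irreducible under every open subgroup. So the Zariski closure of the image surjects onto both factors. By Goursat's lemma, it is either the whole product or the graph of an isomorphism. In the second case, the two representations are twists of each other. The twisting character is at most quadratic, since both determinants are cyclotomic. Then \cite{Fa} gives a linear isogeny, contrary to our assumption.

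The equality $t_v(B_1)=t_v(B_2)$ puts Frobenius in the proper closed subset of $\PGL_2\times\PGL_2$ on which $\Tr(g^{120})^2/\det(g^{120})$ takes the same value on both components. This subset has measure zero in the Galois image, so the last claim follows from the Chebotarev density theorem; see \cite{Se}.
\end{proof}

\begin{para}\label{Sigma}
Let $\Sigma$ be the set of $\sigma\in\Gal(K_1/\bQ)$ for which $A^\sigma$ is isogenous to $A$. For $\sigma\in\Sigma$, fix an isogeny $\psi_\sigma\colon A^\sigma\to A$, with $\psi_1$ the identity, and let $d_\sigma$ be its degree. Since $\End^0(A_{\overline K})=F$, this isogeny is either linear or conjugate-linear. We put $\eta_\sigma=1$ in the first case, and $\eta_\sigma=-1$ in the second.
\end{para}

\begin{defn}
Let $R$ be a nonempty finite set of odd primes which are inert in $F$. A prime of $K_1$ is \emph{$R$-special} if $A$ has good ordinary reduction there, and the geometric special fiber has a special class of some type $(m,\nu)$, where $\nu$ has order at least $4$ and $\ord_q(m)$ is odd for all $q\in R$.
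\end{defn}

\begin{para}\label{choosef}
Fix such a set $R$, and fix $\mu\in P^\vee/P$ of order at least $4$. Consider the positive $m\in\Nm(\mu)/\Nm\fc+\bZ$ with $\ord_q(m)=1$ for all $q\in R$. By the Chinese remainder theorem, they meet infinitely many square classes. We choose an infinite set $J$ of them whose elements are distinct modulo the group generated by $\bQ^{\times2}$ and the $d_\sigma$. Let $f$ be the function given by Lemma~\ref{function}.
\end{para}

\begin{para}\label{choosel}
We apply Lemma~\ref{monodromy} to the surfaces $A^\sigma$, both with their given $\cO$-actions and with the conjugate actions. We find a prime $v$ of $K_1$ of degree one, over an unramified prime $\ell\nmid30\prod_\sigma d_\sigma$, such that the following hold for all $\sigma\in\Gal(K_1/\bQ)$:
\begin{itemize}
\item[(a)] $A^\sigma$ has good ordinary reduction at $v$, and $t_v(A^\sigma)\neq t_v(A^\sigma)'$;
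\item[(b)] $t_v(A^\sigma)\neq t_v(A)$, unless $\sigma\in\Sigma$ and $\eta_\sigma=1$;
\item[(c)] $t_v(A^\sigma)\neq t_v(A)'$, unless $\sigma\in\Sigma$ and $\eta_\sigma=-1$.
\end{itemize}
The prime $\ell$ splits completely in $K_1$, so it is as in \ref{hecke}. We use $v$ to embed $K_1$ in $\bQ_\ell$, and we regard each $A^\sigma$ as an RM surface over $\bZ_\ell$.

Each $A^\sigma_v$ is absolutely simple. Indeed, it would otherwise be geometrically isogenous to the square of an elliptic curve, with CM field $k$ say. Its Frobenius $\pi$ would lie in the centralizer $Fk$ of $F$, and a power of $\pi$ would lie in $k$. Then $\pi$ and its conjugate over $k$ would differ by a root of unity in $Fk$. This gives $\pi^{120}\in k$, contrary to (a). So \S\ref{sec_local} applies to every $A^\sigma$, for both $\fl$ and $\fl'$.
\end{para}

\subsection{The local symbols}

\begin{proposition}\label{reciprocity}
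Suppose that $K_1$ has no $R$-special prime. Then for all $n\geq1$,
\[\sum_{\sigma\in\Gal(K_1/\bQ)}\bigl(\log U_n(A^\sigma,\fl)-\log U_n(A^\sigma,\fl')\bigr)\equiv0\pmod{\ell^n}.\]
\end{proposition}
\begin{proof}
For $C\in\cC_n(A,\fl)$, let $K_C=K_1(C)$ be its field of definition, and put $\beta_C=f(A/C)$. Since $A/C$ has Picard number $2$, we have $\beta_C\in K_C^\times$. Let $a_C$ be the Galois character on $C$, and define
\[\chi_C=(a_C^2\varepsilon^{-1})^{120}\bmod\ell^n\colon\ \Gal(\overline\bQ/K_C)\longrightarrow(\bZ/\ell^n\bZ)^\times.\]
By Artin reciprocity, the product of the symbols $\chi_C(\rec_w\beta_C)$ over all places $w$ of $K_C$ is $1$. The archimedean symbols are trivial, because $\chi_C$ is a square.

Let $w\nmid\ell$ be finite. By semistability, every $g$ in the inertia group satisfies $(g-1)^2=0$ on the Tate module. Thus $(a_C(g)-1)^2\equiv0\pmod{\ell^{2n}}$, so $a_C(g)\equiv1\pmod{\ell^n}$. Hence $\chi_C$ is unramified at $w$, and the symbol is trivial if $\beta_C$ is a unit.

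If $\beta_C$ is not a unit at $w$, then $A/C$ has good reduction, with a special class of type $(m,\mu)$ for some $m\in I$. The reduction of $A$ then has a special class of type $(\ell^{2n}m,\lambda^{2n}\mu)$. It cannot be ordinary, since there is no $R$-special prime. By Lemma~\ref{quat}, it is supersingular. By \eqref{scalar}, the $120$th power of Frobenius acts on $V_\fl A$ as a scalar. The square of this scalar is its determinant, which is given by $\varepsilon$. So $\chi_C$ is trivial on Frobenius, and the symbol is again trivial.

Now let $w\mid\ell$, so that $\beta_C$ is a unit. Let $i(C)$ be computed at $w$. By \eqref{inertia}, the restriction of $\chi_C$ to inertia is $\varepsilon^{120}$ if $i(C)\geq n$, and $\varepsilon^{-120}$ otherwise. By \eqref{lcft}, the symbol is $\Nm_{K_{C,w}/\bQ_\ell}(\beta_C)^{-120}$ in the first case, and the inverse of this in the second.

We multiply over representatives $C$ of the Galois orbits in $\cC_n(A,\fl)$. The embeddings of the corresponding fields $K_C$ in $\overline\bQ_\ell$ are in bijection with the pairs consisting of $\sigma\in\Gal(K_1/\bQ)$ and an element of $\cC_n(A^\sigma,\fl)$. Let $U=\prod_\sigma U_n(A^\sigma,\fl)$, and let $V$ be the analogous product over the subgroups with $i(C)<n$. We have shown that $U^{120}\equiv V^{120}\pmod{\ell^n}$. Therefore
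\[U^{240}\equiv(UV)^{120}=\Nm_{K_1/\bQ}\bigl((T_{\fl,n}f)(A)\bigr)^{120}\pmod{\ell^n}.\]
The same congruence holds for $\fl'$, and the right-hand sides agree by Proposition~\ref{symmetry}. We conclude by taking logarithms, since $\ell\nmid240$.
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}
In \S\S\ref{sub_nonvanish}--\ref{sub_square}, we keep the assumption $\End(A)=\End(A_{\overline K})=\cO$. We distinguish two cases, according to whether the following condition holds:
\begin{equation}\tag{$*$}
\text{there is no $\sigma\in\Sigma$ for which $\eta_\sigma=-1$ and $d_\sigma$ is a square.}
\end{equation}
The main case is the one in which it holds, as it always does for $K=\bQ$.

\subsection{Nonvanishing of the contribution at $\ell$}\label{sub_nonvanish}

\begin{lemma}\label{exponentials}
Let $z_0,z_1,\dots$ be distinct elements of $\bZ_\ell$, and let $b_k\in\bQ_\ell$ tend to $0$. If $\sum_kb_kz_k^j=0$ for all $j\geq0$, then every $b_k$ is $0$.
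\end{lemma}
\begin{proof}
The bounded functional $g\mapsto\sum_kb_kg(z_k)$ vanishes on polynomials. By Mahler's theorem, it vanishes on all continuous functions on $\bZ_\ell$. We apply it to the characteristic functions of balls shrinking to $z_k$.
\end{proof}

\begin{theorem}\label{key}
If $(*)$ holds, then $K_1$ has an $R$-special prime for every $R$.
\end{theorem}
\begin{proof}
Suppose that there is none, and choose $f$ and $\ell$ as in \ref{choosef} and \ref{choosel}. The Serre--Tate coordinates of $A$ at $v$ are not both zero, since otherwise \eqref{lift} would give $A$ complex multiplication. After exchanging the names of $\fl$ and $\fl'$ if necessary, we may assume that the coordinate $y$ of $A[\fl'^\infty]$ is nonzero.

Let $i$ run over the pairs $(\sigma,\fq)$, with $\sigma\in\Gal(K_1/\bQ)$ and $\fq\in\{\fl,\fl'\}$. Put $\eta_i=1$ if $\fq=\fl$, and $\eta_i=-1$ otherwise. We apply \S\ref{sec_local} to $A^\sigma$, with $\fq$ in the role of $\fl$ and with one value of $h$ for all $i$. This gives $M_i$, $\alpha_i$, $u_i$ and $G_{i,n}$, and the second Serre--Tate coordinate $y_i$ of $A^\sigma$. We drop the subscript when $i=(1,\fl)$. Call $i=(\sigma,\fq)$ \emph{linked} if $\sigma\in\Sigma$ and $\eta_i=\eta_\sigma$.

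\medskip
\emph{Step 1: an exact identity.} Fix $n\geq0$, and define
\[\Theta(j)=\sum_i\eta_i\log G_{i,n}([u_i^j]y_i)\qquad(j\in\bZ_\ell).\]
By Proposition~\ref{reciprocity} for $n+hj$ and Proposition~\ref{limit}(1),(2), we have $\Theta(j)\to0$ as $j\to+\infty$ through the integers. The function $\Theta$ is continuous on $\bZ_\ell$. So for every integer $j\geq0$,
\[\Theta(j)=\lim_{N\to\infty}\Theta(j+\ell^N)=0.\]
The logarithm and exponential of the formal group express $[z]y_i$ as a power series in $z$, whose coefficients lie in $\ell\bZ_\ell$ and tend to $0$. Hence $\log G_{i,n}([z]y_i)=\sum_kb_{i,k}z^k$ with $b_{i,k}\to0$, and
\begin{equation}\label{identity}
\sum_i\sum_{k\geq0}\eta_i\,b_{i,k}\,(u_i^k)^j=0\qquad\text{for all }j\geq0.
\end{equation}

\medskip
\emph{Step 2: if $u^a=u_i^b$ with $a,b\geq1$, then $i$ is linked.} Put $\gamma=(\overline\alpha/\alpha)^a\in M$ and $\gamma_i=(\overline\alpha_i/\alpha_i)^b\in M_i$. Each has negative valuation at exactly one of the four primes above $\ell$, namely at $\fL_1$. In particular, neither lies in a proper subfield. The equality $e_2(\gamma)=e_2(\gamma_i)$ therefore gives an isomorphism $\theta\colon M\to M_i$ which is compatible with the embeddings $e_2$ and takes $\gamma$ to $\gamma_i$.

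It follows that $\theta$ respects both $\fL_1$ and $\fL_2$. So if $\pi$ and $\pi_i$ are the Frobenius endomorphisms, then $\theta(\pi)/\pi_i$ is a unit all of whose complex absolute values are $1$. It is a root of unity, and $\theta(\pi^{120})=\pi_i^{120}$. Since $\theta(\fl)=\fq$, the map $\theta$ is the identity on $F$ if $\fq=\fl$, and is the conjugation of $F$ otherwise. Conditions (b) and (c) of \ref{choosel} now show that $i$ is linked.

\medskip
\emph{Step 3: reduction modulo $\ell$.} Let $i=(\sigma,\fq)$ be linked. The isogeny $\psi_\sigma$ has degree prime to $\ell$, and it identifies $A^\sigma[\fq^\infty]$ with $A[\fl^\infty]$. It therefore identifies the two deformation spaces, compatibly with their factors. Under this identification $y_i=y$, and the uniqueness argument in Lemma~\ref{alpha} gives $u_i=u$. The surface $\cB_\sigma$ over $\bF_\ell[[Y]]$ attached to $i$ in \ref{ST} has an isogeny of degree $d_\sigma$ to $\cB$.

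By \eqref{identity}, Step 2 and Lemma~\ref{exponentials}, we have $\sum_{i\text{ linked}}\eta_ib_{i,k}=0$ for all $k\geq1$. Since $y\neq0$, this says that the power series $\prod_{i\text{ linked}}G_{i,n}^{\eta_i}$ is constant. This holds for every $n$. Put
\[g=\prod_{\sigma\in\Sigma}f(\cB_\sigma)^{\eta_\sigma}\in\bF_\ell[[Y]]^\times.\]
By Proposition~\ref{limit}(3), the ratio $(g\circ[u])/g$ is constant, and its value at $Y=0$ is $1$. By Lemma~\ref{dense}(1), we conclude that $g\in\bF_\ell^\times$.

\medskip
\emph{Step 4: $g$ has a zero.} By Lemma~\ref{dense}(2), the surface $\cB$ embeds the function field of $\cH_{\bF_\ell}$ in $\bF_\ell((Y))$. The geometric generic fibers of the $\cB_\sigma$, and the isogenies between them, are defined over a finite extension $E$ of this function field, because these isogenies have degree prime to $\ell$.

Choose $m\in I$ with $c_m>0$. The fiber of $\cZ(m,\mu)$ at $\ell$ is a nonempty curve in $\cH_{\bF_\ell}$. Choose a discrete valuation of $E$ centered at one of its generic points. After enlarging $E$, all the $\cB_\sigma$ have good reduction at this valuation. Let $B_\sigma$ be their geometric special fibers. The surface $B_1$ has a special class of norm $m$. By Lemma~\ref{rankone}, every special class on $B_1$ has norm in $m\bQ^{\times2}$. Hence every special class on $B_\sigma$ has norm in $d_\sigma m\bQ^{\times2}$.

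Suppose that $B_\sigma$ lies on $\cZ(m_1,\mu)$ with $m_1\in I$. By the choice of $J$, we have $m_1=m$, and then $d_\sigma$ is a square. By $(*)$, we have $\eta_\sigma=1$. So for each $\sigma\in\Sigma$ there are two possibilities: either $f$ is invertible at $B_\sigma$, or else $f$ is regular and vanishes at $B_\sigma$ and $\eta_\sigma=1$. The second possibility occurs for $\sigma=1$. Thus $g$ has positive valuation, which contradicts Step 3.
\end{proof}

\subsection{Conjugate-linear isogenies of square degree}\label{sub_square}
When $(*)$ fails, the factors of $g$ may cancel. In that case the Chebotarev density theorem gives the primes directly.

\begin{proposition}\label{square}
If $(*)$ fails, then there are infinitely many primes $v$ of $K$ of good ordinary reduction for which $\End^0(A_v)$ is not commutative.
\end{proposition}
\begin{proof}
Let $\psi\colon A^\sigma\to A$ be conjugate-linear of square degree, and fix a prime $p_0=\fp\fp'$ which splits in $F$. For $\tau\in\Gal(\overline\bQ/\bQ)$ extending $\sigma$, the composite $\theta(\tau)=\psi\circ\tau$ is an automorphism of $V_{p_0}A=V_\fp A\oplus V_{\fp'}A$ which exchanges the two summands.

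By Lemma~\ref{monodromy}, the image of $\Gal(\overline\bQ/K_1)$ is Zariski dense in $\PGL(V_\fp A)\times\PGL(V_{\fp'}A)$. So, as $\tau$ varies, the elements $\theta(\tau)^2$ are Zariski dense in $\PGL(V_\fp A)$. In particular, $\theta(\tau)^{240[K_1:\bQ]}$ is not a scalar on $V_\fp A$ for a nonempty open set of $\tau$. This set contains Frobenius elements at places above infinitely many primes $p$.

Take such a Frobenius element $\tau$, with $p$ large. Let $v$ be the corresponding prime of $K$, and let $e$ be its residue degree. The reduction of $A^\sigma$ is the Frobenius twist of the reduction of $A$. Composing $\psi$ with the relative $p$-power Frobenius gives a conjugate-linear isogeny $\phi$ from $A_{\overline\bF_v}$ to itself, which acts on the Tate module as $\theta(\tau)$. Since $\sigma^e$ fixes $K$, we have
\[\phi^e=c\,\pi_v,\qquad c=\psi\circ\psi^\sigma\circ\dots\circ\psi^{\sigma^{e-1}}\in\End(A_{\overline K})=\cO,\]
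where $\pi_v$ is the Frobenius of $A_v$. As $c$ is linear, $e$ is even.

A fixed polarization of $A$ pulls back under $\psi$ to $b$ times its $\sigma$-conjugate, where $b\in F$ is totally positive and $bb'=\deg\psi$. Iterating, we find $c^2=(\deg\psi)^{e/2}$, so $c\in\bZ$. Therefore $\phi$ commutes with $\pi_v$ and is defined over $\bF_v$. This shows that $\End^0(A_v)$ is not commutative.

By \eqref{scalar} and the choice of $\tau$, the surface $A_v$ is not supersingular. Its $p$-rank is not $1$ either, because the anticommuting isogenies $\phi$ and $\sqrt D$ cannot act on an \'etale Tate module of rank one. So $A_v$ is ordinary.
\end{proof}

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{newform}}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $A_{\overline K}$ is simple, with complex multiplication by a quartic field $M$. Then $M$ contains no imaginary quadratic field. An ordinary reduction which is geometrically nonsimple would have geometric endomorphism algebra $M_2(k)$, with $k$ imaginary quadratic. The field $M$ would be a maximal subfield of $M_2(k)$, and would contain $k$. So there is no such reduction, and (2) implies (1).

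Now assume (1). By Lemma~\ref{product}(1), it is enough to find infinitely many primes $v$ of good ordinary reduction with $\End^0(A_v)$ noncommutative. This property is invariant under isogeny over $K$, so we may assume that $\cO\subset\End(A)$. By the classification of endomorphism algebras, $\End^0(A_{\overline K})$ is either noncommutative or equal to $F$.

In the first case, take a finite extension of $K$ over which all endomorphisms are defined and the ordinary primes have density one \cite{Og}. Its ordinary primes of degree one have the same residue fields as the primes of $K$ below them, and they give what we need.

In the second case, Proposition~\ref{square} allows us to assume $(*)$. By Lemma~\ref{quat}, the reduction at an $R$-special prime $w$ is geometrically isogenous to the square of an elliptic curve, and no $q\in R$ splits in the CM field $k_w$ of this curve. Given finitely many imaginary quadratic fields, we can choose $R$ to contain, for each of them, an odd prime which splits in that field and is inert in $F$. Theorem~\ref{key} then gives a prime $w$ for which $k_w$ is none of the given fields.

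We thus obtain infinitely many primes $w$ of $K_1$, each of which is $R$-special for some $R$. All but finitely many lie over primes $v$ of $K$ at which $A$ has good reduction. For these, $A_v$ is an ordinary RM surface over $\bF_v$, and $\End^0(A_v)$ is noncommutative by Lemma~\ref{product}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{newform}]
Let $A/\bQ$ be the abelian surface attached to the newform, and let $F\subset\End^0(A)$ be the coefficient field. Suppose that $A_{\overline\bQ}$ were simple with complex multiplication by $M$. Then Galois would act on $M$ through $\Gal(M/F)$, so the action of $M$ would be defined over a field of degree at most $2$. This is impossible, since that field must contain the reflex field, which is quartic.

So Theorem~\ref{main} applies. For infinitely many $p$, the characteristic polynomial of Frobenius is $(T^2-aT+p)^2$, with $a\in\bZ$ prime to $p$. The polynomial $T^2-aT+p$ is irreducible over the real field $F$. By the Eichler--Shimura relation it equals the Hecke polynomial at $p$, and hence $a_p=a$.
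\end{proof}

\end{document}
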